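\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textnormal{(\roman*)},itemsep=0.2em}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sC}{\mathscr C}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dev}{dev}
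\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Four-dimensional Ricci flow through\\ asymptotically conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed four-dimensional Ricci flow can be continued past its
first singular time whenever each singular point has a tangent flow generated
by a smooth asymptotically conical shrinker. The continuation is an exact Ricci
flow on a closed orbifold, its curvature is bounded by $C/t$, and Perelman's
entropy stays monotone across the singular time. Nothing is assumed about the
curvature or topology of the cones, the stability of the solitons, or the rate
of convergence. The proof counts discretely self-similar Ricci flows modulo two
and evaluates this count by excision.
\end{abstract}

\tableofcontents

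\section{Introduction}

A principal reason for identifying singularity models is to continue the flow
past them. In dimension three this is achieved by Perelman's surgery
\cite{Per2}. In dimension four a new kind of model appears, the asymptotically
conical (AC) shrinker, and it cannot be avoided. Every AC shrinker arises from
some closed Ricci flow \cite{Sto}, and the shrinker of Feldman--Ilmanen--Knopf
\cite{FIK} arises from an open set of initial metrics \cite{KO}. Li--Yan--Zhang
\cite{LYZ} recently showed that an AC tangent flow is unique in a fixed gauge
and that the singular point is isolated. We study what happens after the
singular time.

It was proposed in \cite{FIK} that the flow should leave the singularity along
an expanding soliton with the same asymptotic cone. Gianniotis--Schulze
\cite{GS} constructed such flows for cones with nonnegative curvature operator,
using the stable expanders of Deruelle \cite{Der}. Kim--Ozuch \cite{KO} applied
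this to the FIK singularity. They point out that this is the one step of their
analysis that needs a curvature sign on the cone. For the K\"ahler--Ricci flow,
see Chen--Hallgren--Lavoyer \cite{CHL}. In mean curvature flow,
Chodosh--Daniels-Holgate--Schulze \cite{CDS} flow out of conical singularities
by means of the outermost solutions, which have no counterpart for Ricci flow.

There are two obstacles in general. The first is to find expanders.
Bamler--Chen \cite{BC} introduced a degree theory for them in dimension four
and computed the degree when the link is $S^3/\Gamma$. They asked for the degree
of $S^1\times D^3$ and of boundary connected sums; see also \cite{Raj}. The
second obstacle remains even when an expander is given. The estimate of
\cite{LYZ} controls the singularity only at a logarithmic rate. Four-dimensional
expanders can be unstable \cite{DOS}, and they are not known to be
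nondegenerate. A slowly decaying error can push the flow along the kernel of the
linearized operator, so there is no reason for a given expander to model a
solution. We therefore do not choose an expander. We trap the flow near the
compact set of all of them, and obtain a trapped flow from a parity argument.

To state the results, recall that a closed connected orientable three-manifold
$N$ with positive scalar curvature is a connected sum of space forms
$S^3/\Gamma_i$ and copies of $S^1\times S^2$ \cite{Per2}. Let $X_N$ be the
corresponding boundary connected sum of the orbifolds $D^4/\Gamma_i$ and copies
of $S^1\times D^3$. Singular points and tangent flows refer to the spacetime
completion of Fang--Li \cite{FL}, as in \cite{LYZ}.

\begin{Theorem}[Main result]\label{thm:main}
Let $(\cM^4,g(t))_{-2\le t<0}$ be a closed Ricci flow with first singular time
$0$. Suppose that at every singular point one tangent flow is generated by a
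complete smooth AC shrinker. Let $\cM_0\subset\cM$ be the open set where the
curvature stays locally bounded, and let $g(0)$ be the limit metric on it. Then
there are a closed orbifold $\cM_+\supset\cM_0$ and a Ricci flow
$(\cM_+,g(t))_{0<t\le T}$ with the following properties.
\begin{enumerate}
\item The two flows form a smooth Ricci flow on $\cM_0\times[-2,T]$. As
$t\searrow0$, the components of $(\cM_+,g(t))$ converge in the Gromov--Hausdorff
sense to those of the metric completion of $(\cM_0,g(0))$. This completion adds
one point for each end of each shrinker.
\item $|\Rm|\le C/t$ for $t>0$. Every sequence of parabolic blow-ups at an added
point subconverges to a gradient expander with positive scalar curvature,
asymptotic to the cone of the corresponding end.
\item $\min\Sc_{g(t)}$ and $\boldsymbol\mu(g(t),\tau-t)$, $t<\tau$, are
nondecreasing across $t=0$.
\item If the links are orientable, then $\cM_+$ is obtained from $\cM$ by
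removing the compact core of each shrinker and attaching $X_N$ along each
resulting boundary component $N$.
\end{enumerate}
\end{Theorem}

We deduce this from an existence theorem for conical initial data, which
requires no rate of convergence.

\begin{Theorem}\label{thm:conical}
Let $(\cM_0^4,g_0)$ be the union of a compact manifold with boundary and
finitely many ends $(0,r_0)\times N_i$. Suppose that on each end there is a cone
metric $g_C$ with positive scalar curvature such that
\[
 r^j|\nabla^j(g_0-g_C)|\longrightarrow0\quad\text{as }r\to0,
 \qquad\text{for every }j\ge0 .
\]
Then there is a Ricci flow $(g(t))_{0<t\le T}$ on a closed orbifold
$\cM_+\supset\cM_0$ which converges to $g_0$ as $t\searrow0$, smoothly on
$\cM_0$ and in the Gromov--Hausdorff sense, and which satisfies
Theorem~\ref{thm:main}\textnormal{(ii)}. Each orientable end is capped by
$X_{N_i}$.
\end{Theorem}

We do not claim that the continuation is unique, and we do not treat
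cylindrical singularities or later singular times.

To prove Theorem~\ref{thm:conical}, we approximate the initial metric near a tip
by metrics that are periodic in $\log r$. Flows with the same discrete symmetry
solve a Fredholm equation, so they can be counted modulo two. Degree theory for
discretely self-similar solutions was used for the Navier--Stokes equations by
Tsai \cite{Tsai}. For Ricci flow no a priori curvature bound is available. In
its place we use a relative entropy, modeled on that of Deruelle--Schulze
\cite{DS}, to show that a flow out of the exact cone which stays near the set of
expanders is itself an expander. The count therefore equals the number of
expanders. The existence of one expander would not suffice here. We need their
number to be odd.

\begin{Theorem}\label{thm:parity}
Let $N$ be closed, connected and orientable, and let $g_C$ be a cone over $N$
with positive scalar curvature. The expanders with positive scalar curvature on
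the interior of $X_N$ that are asymptotic to $g_C$ form a compact set, and its
parity in the sense of Lemma~\ref{lem:parity} is odd.
\end{Theorem}

Our count is a mod two version of the degree of \cite{BC}, and
Theorem~\ref{thm:parity} contains the existence statement conjectured there in
the case of positive scalar curvature. We prove it by showing that the parity
does not change when a one-handle is cut. The link is chosen to consist of
almost round pieces joined by thin necks, and the handle is cut inside an almost
flat region. The solutions near the necks are never classified. The cutting
homotopy passes through solitons with a forcing term, so we develop the counting
and the estimates in that generality.

Section~\ref{sec:prelim} sets up the weighted spaces and the parity.
Section~\ref{sec:estimates} proves the a priori estimates, and
Section~\ref{sec:excision} proves Theorem~\ref{thm:parity}. In
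Section~\ref{sec:flows} we construct Ricci flows out of almost conical metrics.
Section~\ref{sec:through} contains the proofs of Theorems~\ref{thm:conical}
and~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

Until Section~\ref{sec:through}, orbifolds have isolated singularities and $N$
is a closed orientable three-manifold, possibly disconnected. For a metric
$\gamma$ on $N$, put
\[
 \sC=(0,\infty)\times N,\qquad g_C=dr^2+r^2\gamma,\qquad
 \mathbf X=\tfrac r2\partial_r .
\]
We call $\gamma$ \emph{positive} if $\Sc_\gamma>6$, that is, if $\Sc_{g_C}>0$.
Write $C^\infty_{-a}$ for the smooth tensors with $|\nabla^jh|=O(r^{-a-j})$ for
all $j$. Let $g_\gamma$ be the value at $t=1$ of the second-order Taylor
polynomial of the formal Ricci flow starting at $g_C$.

A \emph{filling} of $N$ is a four-orbifold $M$ without compact components,
together with an identification of the complement of a compact set with
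$(r_0,\infty)\times N$. A \emph{pair} $q=(g,V)$ is a metric and a vector field on
a filling, with $g-g_\gamma$ and $V-\mathbf X$ in $C^\infty_{-5}$. Pairs carry the
$C^\infty_{-5}$ topology. Set
\[
 E(g,V)=\Ric+\tfrac12g-\tfrac12\cL_Vg,\qquad
 \Delta_V=\Delta+\nabla_V,\qquad Q=\Sc+|V|^2 .
\]
An \emph{expander} is a pair with $E=0$. A \emph{gauge transformation} is a
diffeomorphism of fillings which near infinity has the form $\exp Y$ with
$Y\in C^\infty_{-5}$.

Conjugating the flows of $V$ and $\mathbf X$ from infinity puts any pair in
\emph{polar gauge}, in which $V=\mathbf X$ near infinity. This gauge is unique up
to compactly supported diffeomorphisms. The flow of $-V$ then extends the end
chart to an open embedding $\sC\subset M$, and $M\setminus\{r>r_1\}$ is compact
for every $r_1>0$. We set $r=0$ on $M\setminus\sC$. If $\phi_t$ is generated by
$-V/t$ and $\phi_1=\mathrm{Id}$, then $g(t)=t\phi_t^*g$ satisfies
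\begin{equation}\label{eq:flow}
 \partial_tg=-2\Ric+2E(t),\qquad E(t)=\phi_t^*E,
\end{equation}
and $g(t)\to g_C$ smoothly on each set $\{r\ge r_1\}$ as $t\to0$.

\subsection{Weighted H\"older spaces and estimates}

Let $\boldsymbol\rho\ge1$ be a smooth function equal to $r$ near infinity. Let
$\cC^k$ consist of the tensors for which $\boldsymbol\rho^{5+j}\nabla^jh$,
$j\le k$, is bounded in $C^{0,1/2}$ on unit balls, and put
\[
 \cD^k=\{h:\ h,\ \nabla h,\ \nabla^2h,\ \nabla_Vh\in\cC^k\}.
\]
Similar spaces are used in \cite{Der,BC,LYZ}. A tensor has \emph{Gaussian decay}
if all its derivatives are $O(e^{-\beta r^2/4})$ for every $\beta<1$.

\begin{Lemma}\label{lem:linear}
Let $P=\Delta_V+c:\cD^k\to\cC^k$, where $c\in C^\infty_0$ is an endomorphism
field with symmetric part $c'$.
\begin{enumerate}
\item If $c'\le-c_0<0$, then $P$ is an isomorphism.
\item If $c'=O(r^{-2})$, then $P$ is Fredholm of index zero.
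\item Suppose $h\in C^\infty_{-2}$ and $a^{ij}=g^{ij}+O(r^{-2})$ satisfy
$|a^{ij}\nabla_i\nabla_jh+\nabla_Vh|\le Cr^{-1}(|h|+|\nabla h|)$ near infinity.
Then $h$ has Gaussian decay.
\end{enumerate}
\end{Lemma}

\begin{proof}
Pullback by $\phi_t$ turns $Ph=f$ into a heat equation with bounded coefficients
for $\frac12\le t\le1$. By the Schauder estimate in the space variables
\cite{Bra}, the H\"older norms of $\nabla h$, $\nabla^2h$, and hence
$\nabla_Vh$, are bounded by that of $f$ and the supremum of $h$. This holds with
any polynomial weight.

In case (i), $(\ell+\boldsymbol\rho^2)^{-5/2}$ is a strict supersolution for
large $\ell$. Exhaustion and the maximum principle prove the claim for $k=0$.
The tensor $\nabla^jh$ solves an equation of the same type, in which $c'$ is
increased by $j/2+O(r^{-2})$. By induction its right side is $O(r^{-5-j})$.
Comparison with $Cr^{-5-j}+\eps r^{-1-j}$ near infinity, followed by $\eps\to0$,
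gives the claim for all $k$. In case (ii), the same argument with the
supersolutions $\boldsymbol\rho^{-5}$ and $\boldsymbol\rho^{-1}$ inverts $P$
minus a large compactly supported function. The difference is a compact operator.

In case (iii), for each $p>1$ the function $|h|^p$ is a subsolution of
$a^{ij}\nabla_i\nabla_j+\nabla_V+C_pr^{-1}$. Compare it with
$Ce^{-\beta r^2/4}+\eps r^{-1}$ and let $\eps\to0$. The derivatives are estimated
by interpolation.
\end{proof}

We call $v$ \emph{harmonic} if $\Delta_Vv=\frac12v$ and $v-v^0\to0$ at infinity,
where $v^0=r\iota$ for some $\iota\in C^\infty(N)$. Then
$v(t)=\sqrt t\,v\circ\phi_t$ solves the heat equation along \eqref{eq:flow} with
initial value $v^0$. By Lemma~\ref{lem:linear}(i), each $\iota$ determines a
unique $v$. It differs by an element of $C^\infty_{-5}$ from the second-order
Taylor polynomial of the formal solution, and it depends smoothly on the pair.

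\subsection{Slices and parity}\label{sec:slices}

The \emph{slice} through a pair $q_0=(g_0,V_0)$ consists of
\[
 g=g_0+h,\qquad V=V_0+g^{ij}\bigl(\Gamma(g)-\Gamma(g_0)\bigr)_{ij},
 \qquad h\in\cD^{10}\text{ small}.
\]
On it, $-2E$ is a real-analytic map into $\cC^{10}$, and its linearization at
$q_0$ has the form in Lemma~\ref{lem:linear}(ii). A diffeomorphism $\phi$ moves
$(g,V)$ into the slice exactly when
$\Delta_{g,g_0}\phi+d\phi(V)=V_0\circ\phi$. The linearization of this equation is
$Y\mapsto\Delta_VY+\Ric(Y)-\nabla_YV$, for which $c'=E-\frac12g$. Thus, if
$|E(q_0)|\le\frac14$, as it always will be, every nearby pair is moved into the
slice by a unique small gauge transformation. In polar gauge, gauge
transformations are isometries equal to the identity near infinity. Hence
stabilizers are trivial, and gauge transformations between two convergent
sequences subconverge. The space of gauge classes is therefore Hausdorff, and
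small slices give local charts.

A \emph{harmonic chart} is a branch $\sigma_q:\Omega\to M$ of the inverse of a map
$u:M\to\R^4$ with harmonic components. Here $\Omega$ and $u^0$ are fixed, and
$\sigma_q$ depends continuously and equivariantly on $q$. Near a compact set of
pairs, such charts exist on distant balls in every end. We consider equations
\begin{equation}\label{eq:general}
 E(q)=\sum_i(\sigma^i_q)_*T_i(q)
\end{equation}
with finitely many harmonic charts. Each $T_i$ is gauge invariant, and is a $C^1$
map from each slice to the Schwartz tensors supported in a fixed closed subset
of the interior of $\Omega_i$. The right side then has compact differential. By
the estimates in Lemma~\ref{lem:linear}, solutions in a slice belong to
$C^\infty_{-5}$, and all the topologies agree on them. A solution is
\emph{nondegenerate} if the linearized equation on the slice has no kernel.
Equivalently, every solution $(\dot g,\dot V)\in C^\infty_{-5}$ of the linearized
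equation is $\cL_Y(g,V)$ for some $Y\in C^\infty_{-5}$. By a \emph{perturbation}
we mean an additional sum of terms $(\sigma_q)_*w$ with $w\in C_c^\infty$.

\begin{Lemma}\label{lem:parity}
Every compact open set $\cK$ of gauge classes of solutions has a parity
$p(\cK)\in\mathbb Z_2$ with the following properties.
\begin{enumerate}
\item If all elements of $\cK$ are nondegenerate, then $p(\cK)=\#\cK$ mod $2$. In
particular, $p(\emptyset)=0$.
\item Let the link and the equation depend smoothly on $\lambda\in[0,1]$. If
$\bigcup_\lambda\cK_\lambda$ is compact and open in the total solution space,
then $p(\cK_\lambda)$ is constant. After a small perturbation, the solutions near
$\cK$ still have parity $p(\cK)$.
\item For the equation $E=0$, given a harmonic chart in each end, there are
arbitrarily small perturbations in these charts that make all solutions near
$\cK$ nondegenerate.
\item If an involution of $N$ preserves the equation and acts freely on $\cK$ by
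changing the end identification, then $p(\cK)=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Use the charts in \eqref{eq:general} and one chart in each end. Let $\psi$ be a
functional annihilating the range of the linearized equation and all
perturbations in these charts. Then $\psi$ annihilates the linearization of the
right side of \eqref{eq:general}. As a distribution it therefore solves the
adjoint of the linearization of $E$, an elliptic system with scalar principal
part. It vanishes on an open subset of each component, so it vanishes by unique
continuation. Compactly supported tensors span the cokernel, by the proof of
Lemma~\ref{lem:linear}(ii). Hence $\psi=0$.

By compactness, a finite-dimensional space $\mathcal P$ of perturbations spans
the cokernel at every point of $\cK$. Near $\cK\times\{0\}$, the perturbed
solutions $([q],w)$ form a topological manifold $\mathcal Z$ of dimension
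$\dim\mathcal P$. The projection $\pi:\mathcal Z\to\mathcal P$ is $C^1$ in each
slice, and $\pi^{-1}(0)=\cK$. Define $p(\cK)$ as the mod two degree of $\pi$ at
$0$. Sard's theorem in finitely many slices gives small $w$ whose solutions are
all nondegenerate, and $p(\cK)$ is their number. The same $w$ computes the degree
for any larger space, so the choice of $\mathcal P$ is irrelevant. This proves
(i), (iii) and the last part of (ii). For the first part of (ii), apply the
construction to $(\pi,\lambda)$, whose degree is constant near
$\{0\}\times[0,1]$. For (iv), choose $\mathcal P$ invariant. Then $\pi$ is the
pullback of a section of a vector bundle under a double cover, so its degree is
even.
\end{proof}

We also use these constructions for families $q(s)$, $s=\log t\in\R$, with
uniform bounds, and the rescaled Ricci flow
\begin{equation}\label{eq:rescaled}
 \partial_sg=-2E(g,V).
\end{equation}
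One replaces $\nabla_V$ by $\nabla_V-\nabla_s$, where $\nabla_s$ is the time
derivative compatible with $g(s)$, and takes the supremum over $s$ in all norms.
The barriers above are strict supersolutions independent of $s$. So
Lemma~\ref{lem:linear}(i),(iii) and the construction of slices are unchanged.
Suppose in addition that the family is periodic up to a compactly supported
diffeomorphism, so that it lives on a bundle over a circle. Then
Lemma~\ref{lem:linear}(ii) and Lemma~\ref{lem:parity} hold for periodic
solutions, with the same proofs. Here unique continuation is the statement that a
solution of a parabolic system with scalar principal part which vanishes on an
open set $B\times I$ vanishes for $s\in I$ on the component containing $B$
\cite{SS}.

\section{A priori estimates for forced expanders}\label{sec:estimates}

In this section and the next, links are positive and fillings satisfy the
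following condition.
\begin{itemize}
\item[(T)] The universal cover $\widetilde M$ of each component is a manifold
whose compact subsets embed in $\R^4$, and every end is $\pi_1$-injective.
\end{itemize}
The interior of $X_N$ satisfies (T), since its universal cover is a tree of
four-balls.

\begin{Definition}
A pair is \emph{$\kappa$-admissible} if $\Sc>0$ and, on the support of $E$,
\[
 |\Rm|\le1,\qquad \sum_{j\le10}|\nabla^jE|\le\kappa|\Ric|^2 .
\]
\end{Definition}

On an expander, the Bianchi identity gives $\Delta V+\Ric(V)=0$, and
\[
 \Delta_V\Sc=-\Sc-2|\Ric|^2,\qquad
 \Delta_V|V|^2=|V|^2+2|\nabla V|^2\ge|V|^2+2|\Ric+\tfrac12g|^2 .
\]
Hence $\Delta_VQ\ge Q+2$. On an admissible pair, these two formulas acquire
errors bounded by $C\kappa|\Ric|^2$ and $C\kappa(1+|V|^2)$. Using also the
evolution of $\Rm$ under \eqref{eq:flow}, we obtain for small $\kappa$
\begin{equation}\label{eq:basic}
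 \Delta_V\Sc+\Sc\le-|\Ric|^2,\qquad \Delta_VQ\ge1,\qquad
 \Delta_V|\Rm|\ge-|\Rm|-C|\Rm|^2 .
\end{equation}
Shi's local estimates hold for \eqref{eq:flow} up to the order allowed by the
bounds on $E$. Indeed, the only new terms in the equation for $\nabla^j\Rm$ are
$\nabla^{j+2}E$ and $\nabla^iE*\nabla^{j-i}\Rm$.

If $v$ is harmonic, then
$\Delta_V|\nabla v|^2=2|\nabla^2v|^2+2E(\nabla v,\nabla v)$. Let
$S=\sup|\nabla v|^2$, and let $C_1$ be a universal constant with $\Sc<C_1$ on the
support of $E$. By \eqref{eq:basic},
$|\nabla v|^2-2\kappa S\min\{\Sc,C_1\}$ is a subsolution of $\Delta_V$. For small
$\kappa$ it follows that
\begin{equation}\label{eq:lip}
 |\nabla v|\le2\sup|\nabla v^0| .
\end{equation}

\subsection{Entropy and pseudolocality}

For a probability density $H$, put
\[
 \cF(H)=\int\Bigl(\frac{|\nabla H|^2}H+\Sc H\Bigr),\qquad
 \cW(H,\tau)=\tau\cF(H)-\int H\log H-2\log(4\pi\tau)-4 .
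\]
If $\sum\chi_j^2=1$, $m_j=\int\chi_j^2H$ and $H_j=\chi_j^2H/m_j$, then
$\sum m_j\cF(H_j)=\cF(H)+4\sum\int|\nabla\chi_j|^2H$. By convexity of $H\log H$,
\begin{equation}\label{eq:split}
 \cW(H,\tau)\ge\sum m_j\cW(H_j,\tau)-4\tau\sum\int|\nabla\chi_j|^2H .
\end{equation}
We use two standard facts for $\Sc\ge0$. First, $\cW\ge-C\eta$ if the metric is
$(1+\eta)$-bi-Lipschitz to a Euclidean domain on the support of $H$. Second, a
Sobolev inequality $\|H\|_{L^2}\le C\cF(H)$ gives a lower bound for $\cW$
independent of $\tau$. Such a bound passes to covers, because pushing $H$ forward
does not increase $\cW$. In particular, $\cW$ is bounded below on $\widetilde M$
and on the preimage $\widetilde\sC\subset\widetilde M$ of the cone.

Let $v$ be harmonic. A number $a$ is an \emph{$A$-regular level} of $v$ if
\[
 \cF(H)\le A\ \text{ and }\ \int(v^0-a)^2H\le A
 \quad\Longrightarrow\quad \cW(H,\tau)\ge-1/A
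\]
for all $\tau\le2$ and all densities $H$ on $(\widetilde\sC,g_C)$ that vanish for
small $r$. This is a condition on the cone alone. A point $x\in M$ is
\emph{$\alpha$-flat} if $|\Rm|(x)\le\alpha$ and the ball of radius $1/\alpha$
about a lift of $x$ is $\alpha$-close in $C^5$ to a Euclidean ball.

The next result is a form of Perelman's pseudolocality theorem \cite{Per1}.
Absorbing a forcing term by completing the square is an idea used by G.~Chen
\cite{GChen}.

\begin{Proposition}\label{prop:pseudo}
Given $\alpha,L>0$, there is $A$ with the following property. Suppose a pair is
$A^{-1}$-admissible, $v$ is harmonic, $|\nabla v^0|\le L$, and $a=v(x)$ is an
$A$-regular level. Then $x$ is $\alpha$-flat and $|\nabla^2v|(x)\le C_0L$, where
$C_0$ is universal.
\end{Proposition}

\begin{proof}
Work with the flow \eqref{eq:flow} on $\widetilde M$. Put $\kappa=1/A$ and
$B=\sqrt{A/2}$.

\emph{Step 1.} We claim that, for large $A$,
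\begin{equation}\label{eq:localW}
 \cW(H,\tau_1)\ge-2/A
\end{equation}
whenever $\tau_1\le1$ and $H$ is a density at a time $t_1\in[\frac12,1]$ with
compact support in $\{|v(t_1)-a|\le B\}$. Extend $H=(4\pi\tau)^{-2}e^{-f}$
backward by the conjugate heat equation of \eqref{eq:flow}, with
$\tau=\tau_1+t_1-t$. The flow has bounded geometry on compact time intervals, so
the usual integrations by parts are valid; see \cite{CTY}. Put
$P=\Ric+\nabla^2f$ and $P_\tau=P-g/2\tau$. Perelman's first variation formulas
give
\begin{align*}
 \frac{d\cF}{dt}&=2\int\langle P,P-E\rangle H\ge\frac14\cF^2-\int|E|^2H,\\
 \frac{d\cW}{dt}&=2\tau\int\langle P_\tau,P_\tau-E\rangle H
 \ge-\frac\tau2\int|E|^2H .
\end{align*}
By \eqref{eq:basic} and \eqref{eq:lip},
\[
 \frac d{dt}\int\Sc H\ge\int|\Ric|^2H,\qquad \frac d{dt}\int(v-a)^2H\ge-8L^2 .
\]
For $t\ge\frac14$ we have $|E|\le C\kappa$. Since $\cF$ is finite up to time
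$\frac12$, its inequality gives $\cF(\frac14)\le C$. At all times
$|E|\le C\kappa|\Ric|$, and $\Sc>0$. Therefore
\[
 \int_0^{1/4}\!\!\int|E|^2H\le C\kappa^2\int\Sc H\Big|_{t=1/4}\le C\kappa^2 .
\]
For $t\le\frac14$ we conclude that $\cF\le C$, that
$\int(v-a)^2H\le B^2+8L^2$, and that $\cW(t_1)\ge\cW(t)-C\kappa^2$.

We now let $t\to0$ with the pair fixed. Since $\Sc>0$ and the link is positive,
$\Sc_{g(t)}\ge c/(r^2+t)$ for some $c>0$. Hence $\int H/(r^2+t)$ stays bounded.
Apply \eqref{eq:split} with two cutoffs that vary logarithmically on
$r_1^2\le r\le r_1$. Let $t\to0$ and then $r_1\to0$. The gradient term and the
mass of the inner piece tend to zero, and $\cW$ of the inner piece is bounded
below. On the outer piece, $g(t)$ and $v(t)$ converge uniformly to $g_C$ and
$v^0$, so regularity of the level applies. Thus $\liminf_{t\to0}\cW(t)\ge-1/A$,
which proves \eqref{eq:localW}.

\emph{Step 2.} A complete Ricci flow with bounded curvature, whose slices satisfy
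$\cW\ge0$ for $\tau\le1$, is flat $\R^4$. Indeed, the entropy of a conjugate heat
kernel is nonpositive, hence zero. The flow is then a shrinker with zero entropy
whose curvature stays bounded at its singular time.

Suppose the proposition fails along a sequence with $A\to\infty$. Put
\[
 K=|\Rm|+|\nabla^2v|^2,\qquad m=\min\{t-\tfrac12,(B-|v-a|)_+^2\}
\]
on $\widetilde M\times[\frac12,1]$. We claim that $mK$ is uniformly bounded.
Otherwise choose $(x',t')$ where $mK$ is at least half its supremum, with values
$m',K'$. Then $K\le8K'$ on the set where $t'-m'/2\le t\le t'$ and
$|v-v(x',t')|\le\sqrt{m'}/2$. On this set $|\nabla v|\le2L$ and
$|\partial_tv|\le C\sqrt{K'}$. As $m'K'\to\infty$, it contains arbitrarily large
backward parabolic neighborhoods after rescaling by $K'$. They are noncollapsed
by \eqref{eq:localW}. A limit is a complete ancient Ricci flow with bounded
curvature and $\cW\ge0$, so it is $\R^4$. The limit of the rescaled functions
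$v-v(x',t')$ is an ancient Lipschitz solution of the heat equation, so it is
affine. This contradicts $K=1$ at the base point.

Thus $K\le C$ where $t\ge\frac34$ and $|v-a|\le B-1$. By the same argument, the
flows based at $x$ converge to $\R^4$ for $\frac34<t\le1$. The functions $v-a$
converge to a $2L$-Lipschitz solution of the heat equation. Both conclusions
follow for large $A$, a contradiction.
\end{proof}

Fix a small universal $\alpha_0$, and let $A_0$ be given by
Proposition~\ref{prop:pseudo} for $\alpha_0$ and $L=3$. From now on
\emph{admissible} means $A_0^{-1}$-admissible.

\begin{Proposition}\label{prop:end}
On an admissible pair, let $d$ be harmonic with $d^0\ge0$, $|\nabla d^0|\le3$ and
$(d^0)^2|\Rm_{g_C}|\le\Lambda$. Suppose all levels above $D_0$ are $A_0$-regular.
There are $D_1$ and $C$, depending only on $D_0$ and $\Lambda$, such that
$\{d\ge D_1\}\subset\sC$ and, wherever $d\ge D_1$ or $d^0\ge D_1$,
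\[
 |d-d^0|\le C,\qquad |\Rm|+|g-g_C|\le Cd^{-2},\qquad
 |v-v^0|\le C\sup|\nabla v^0|
\]
for every harmonic $v$.
\end{Proposition}

\begin{proof}
On $\{d\ge D_0\}$ we have $|\Rm|\le\alpha_0$ and
$\nabla_Vd=\frac12d-\Delta d=\frac12d+O(1)$. So the flow lines of $V$ that start
at a large value of $d$ run to infinity. Integration along them gives the
inclusion and the first estimate. We have
\begin{equation}\label{eq:power}
 \Delta_Vd^{-p}=-\tfrac p2d^{-p}+p(p+1)|\nabla d|^2d^{-p-2}.
\end{equation}
Hence $\beta_\rho=(\Lambda+1)d^{-2}+\alpha_0(\rho/d)^4$ satisfies
$\Delta_V\beta_\rho+\beta_\rho+C\beta_\rho^2<0$ on $\{d\ge\rho\}$, provided
$\rho\ge\rho_0(D_0,\Lambda)$. The inequality $|\Rm|<\beta_\rho$ holds on
$\{d=\rho\}$, and on the part of $\{d\ge\rho\}$ outside a compact set independent
of $\rho$. It therefore holds on all of $\{d\ge\rho\}$ for large $\rho$. As $\rho$
decreases to $\rho_0$, a first contact is excluded by \eqref{eq:basic}. This
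proves the curvature bound, and integrating \eqref{eq:flow} from $t=0$ gives the
metric bound. Finally, interior estimates for the heat equation and
\eqref{eq:lip} bound $\Delta v$, and we integrate along $V$ as before.
\end{proof}

\subsection{Compactness and the gradient property}

Let $\varrho$ denote the harmonic function with $\varrho^0=r$.

\begin{Proposition}\label{prop:compact}
Consider a sequence of admissible pairs whose links converge smoothly to a
positive link. Suppose $|\nabla^jE|\le C_{j,p}|\Ric|^p$ for all $j,p$, with
uniform constants. Then a subsequence converges modulo gauge to a pair with
$\Sc>0$.
\end{Proposition}

\begin{proof}
\emph{Step 1.} All large levels $a$ of $\varrho$ are $A_0$-regular. To see this,
apply \eqref{eq:split} with one cutoff supported in $\{r\le a/2\}$ and the others
supported in almost Euclidean balls of radius $\sqrt a$. The first piece has mass
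at most $4A_0/a^2$, and $\cW$ is uniformly bounded below on the cones.
Proposition~\ref{prop:end} now bounds the curvature of $g(t)$ on
$\{1\le r\le4\}$ for a uniform time. There $E(t)$ and its derivatives vanish to
infinite order at $t=0$. Shi's estimates with initial derivative bounds
\cite[Theorem~14.16]{Chow} and integration of \eqref{eq:flow} show that
$g-g_\gamma$ is bounded in $C^\infty_{-6}$ on a fixed end $\{r\ge D\}$.

\emph{Step 2.} On the core $M\setminus\{r>2D\}$, the inequality $\Delta_VQ\ge1$
gives $Q\le C$. So $\Sc$ and $|V|$ are bounded there. Along a unit-speed geodesic
$c$ we have $\Ric(c',c')\ge\langle V,c'\rangle'-1$. By the second variation
formula, the distance $\ell$ from a point $x$ satisfies $\Delta\ell\le3/\ell+C$ on
every ball about $x$ on which $|V|$ is bounded. Hence $Q-c_1\sqrt{1+\ell^2}$ is a
subsolution of $\Delta_V$ on the largest ball about $x$ in the core, for a uniform
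$c_1>0$. As $0\le Q\le C$, the radius of this ball is bounded. Thus the core lies
within bounded distance of its boundary. The bound for $\Delta\ell$ then gives an
upper volume bound, and a lower bound for the volume ratios of small balls.

\emph{Step 3.} Suppose the curvature is unbounded, and rescale $\widetilde M$ at
its maximum. Then $V$ and $E$ tend to zero. The limit $Z$ is a complete nonflat
Ricci-flat manifold with Euclidean volume growth, and by (T) its compact subsets
embed in $S^4$. We exclude it by an argument of Anderson \cite{And}. By \cite{CN},
$Z$ is asymptotically locally Euclidean with end $S^3/\Gamma$, and $\Gamma\ne1$ by
volume comparison. The Mayer--Vietoris sequence in $S^4$ gives $b_2(Z)=0$, so
$\chi(Z)\le1$ and the signature vanishes. The Hitchin--Thorpe inequality
\cite{Nak} becomes $\frac32|\eta(S^3/\Gamma)|\le1-1/|\Gamma|$. But $S^3/\Gamma$
embeds in $S^4$ only if $\Gamma$ is the quaternion group or the binary
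icosahedral group \cite{CH}. In these cases $|\eta|$ equals $3/4$ and $361/180$,
and the inequality fails.

The curvature and its derivatives are therefore bounded. So are the derivatives
of $V$, by the equation $\Delta V+\Ric(V)=\nabla\tr E-2\dv E$. The cores
subconverge as orbifolds, and the ends subconverge in $C^\infty_{-5}$. The limit
has $\Sc>0$ by \eqref{eq:basic} and the strong maximum principle.
\end{proof}

\begin{Lemma}\label{lem:gradient}
Every expander satisfies $V=\nabla Q$.
\end{Lemma}

\begin{proof}
Let $\Delta_H=-(dd^*+d^*d)$. From $\Delta V=-\Ric(V)$ and $\cL_Vg=2\Ric+g$ we get
\begin{equation}\label{eq:hodge}
 \Delta_HV^\flat+\cL_VV^\flat=V^\flat .
\end{equation}
So $\omega=dV^\flat\in C^\infty_{-2}$ satisfies $\Delta_V\omega=O(r^{-2})\omega$,
and it has Gaussian decay. Put $Y=V-\nabla Q$. Since $\dv V=\Sc+2$, equation
\eqref{eq:hodge} reads
\[
 Y_j=\nabla^i\omega_{ij}+V^i\omega_{ij}
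 =e^{-Q}\nabla^i(e^Q\omega_{ij})+Y^i\omega_{ij}.
\]
Thus $Y$ also has Gaussian decay. Multiply by $e^QY^j$ and integrate. As
$dY^\flat=\omega$, this gives
$\int|Y|^2e^Q=-\frac12\int\omega_{ij}\omega^{ij}e^Q$. Hence $Y=0$.
\end{proof}

Let $\mathfrak X$ be a class of fillings of $N$ that satisfy (T), closed under
gauge transformations. Let $\cK(\mathfrak X,\gamma)$ be the set of gauge classes
of expanders with $\Sc>0$ and link $\gamma$ on these fillings. For positive links
$\Sc>0$ is an open condition, and the set is compact by
Proposition~\ref{prop:compact}. The space of metrics with positive scalar
curvature on $N$ is connected, by Bamler--Kleiner \cite{BK}. After scaling, so is
the space of positive links. Hence
\[
 p(\mathfrak X):=p(\cK(\mathfrak X,\gamma))
\]
is independent of $\gamma$.

\section{The parity of the set of expanders}\label{sec:excision}

\subsection{Links with thin necks}

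Fix finitely many space forms $S^3/\Gamma_i$, with marked points arranged in
pairs, and let $N$ be obtained by connected sums at these pairs. Constants in
this section may depend on these data.

\begin{Lemma}\label{lem:necks}
For small $\eta,\eps>0$ there is a positive metric on $N$ with the following
properties. It equals $(1-\eta)g_{S^3}$ outside the coordinate balls of radius
$\eps/2$ about the marked points. Call the regions corresponding to the balls of
radius $\eps$ the \emph{necks}, and let $\mathcal N\subset\widetilde\sC$ lie over
them. Then, for $\tau\le2$,
\begin{equation}\label{eq:necks}
 \cW(H,\tau)\ge-C\eta(1+\cF(H))-C\int_{\mathcal N}H,\qquad
 \int_{\mathcal N}\frac H{r^2}\le C\eps^2\cF(H),
\end{equation}
where $C$ is independent of $\eta$ and $\eps$.
\end{Lemma}

\begin{proof}
We use a conformal version of the Gromov--Lawson neck. Near a marked point, write
$(1-\eta)g_{S^3}=\phi_0^4|dx|^2$ in stereographic coordinates with $\phi_0(0)=1$.
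Its scalar curvature is $\Sc_0=6/(1-\eta)$. Let $\chi=1$ on $[0,1]$ and $\chi=0$ on
$[2,\infty)$. For a large universal $a_0$ and a small $b$, use the metric
$\phi^4|dx|^2$, where
\[
 a=\sqrt{b/|x|},\qquad \phi=\chi(a/a_0)\,\phi_0+\chi(4|x|/\eps)\,a .
\]
Where both cutoffs equal one, its scalar curvature is
$(\Sc_0\phi_0^5+2a|x|^{-2})/(\phi_0+a)^5$. This is at least $\Sc_0$ for small
$\eps$. On the outer transition region the scalar curvature tends to $\Sc_0$ as
$b\to0$. For $a\ge a_0$ the metric is close to a round cylinder of radius $b$, and
for $a\ge2a_0$ it equals this cylinder. Truncate at $a=3a_0$ and glue in pairs.
The result is positive, and $\Sc_\gamma\ge cb^{-2}$ on $\{|x|\le2b\}$.

Split a function on $\R\times N$ by cutoffs that vary on $b\le|x|\le2b$. Their
squared gradients are bounded by $C\Sc_\gamma$. The two regions are uniformly
bi-Lipschitz to subsets of $\bigsqcup\R\times S^3/\Gamma_i$ and of copies of
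$\R^2\times S^2(b)$. Apply the Sobolev inequality on each, and Hardy's inequality
in $x\in\R^3$ on the first. Pass to the cone by conformal change, using
$\int\psi^2r^{-2}\le\int|\partial_r\psi|^2$. We obtain on $\sC$
\[
 \|H\|_{L^2}+\int_{\text{necks}}\frac H{r^2(|x|+b)^2}\le C\cF(H).
\]
The resulting lower bound for $\cW$ and the bound for the second term pass to
$\widetilde\sC$. This gives the second inequality in \eqref{eq:necks}. For the
first, apply \eqref{eq:split} with cutoffs that vary logarithmically on
$\sqrt b\le|x|\le\eps/2$. If $b$ is small, the gradient term is at most
$\eta\cF(H)$. Moreover, the outer region of $\widetilde\sC$ is
$(1+C\eta)$-bi-Lipschitz to a disjoint union of Euclidean domains, because the
ends are $\pi_1$-injective.
\end{proof}

Choose a smooth function $d_N\ge0$ on $N$ which vanishes on the necks, has
gradient at most $2$, and differs from $\min\{1,\dist(\cdot,\text{necks})\}$ by at
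most $\eps$. Let $d$ be harmonic with $d^0=rd_N$. Suppose $\cF(H)\le A$. If
$\int(d^0-a)^2H\le A$, then $\int_{\mathcal N}H\le A/a^2$. If instead
$\int(r-a)^2H\le A$ with $a\le\eps^{-1/2}$, then splitting $\mathcal N$ at
$r=2\eps^{-1/2}$ gives $\int_{\mathcal N}H\le CA\eps$. So \eqref{eq:necks} shows
that, for every $A$ and all sufficiently small $\eta,\eps$,
\begin{equation}\label{eq:levels}
 \text{the levels } d\ge D_0(A)\text{ and the levels }\varrho\le\eps^{-1/2}
 \text{ are $A$-regular.}
\end{equation}
In particular, Proposition~\ref{prop:end} applies to $d$ with uniform constants.

\subsection{Harmonic coordinates on a sheet}

A \emph{sheet} is a summand $S^3$ whose marked points are among $\pm e_1$. We
identify the cone over the sheet minus its necks with a subset of $\R^4$, and
extend $d^0$ to $\R^4$ by zero. Write $y=(y^1,y')$,
$\langle y\rangle=\sqrt{1+|y|^2}$ and $\zeta=y^1/\langle y\rangle$, and let $g_E$
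be the Euclidean metric. Choose $\iota:N\to\R^4$, with gradient bounded
independently of $\eta$ and $\eps$, which is the inclusion of $S^3$ on a
neighborhood of the sheet minus its necks. Let $u$ be harmonic with $u^0=r\iota$.

\begin{Proposition}\label{prop:chart}
For every $\alpha>0$ there is $D$ such that the following holds for all
sufficiently small $\eta,\eps,\kappa$. On every $\kappa$-admissible pair, $u$ has
an inverse branch $\sigma$ on
\[
 \Omega_\eps=\{d^0\ge D\}\cup\{|y|\le\eps^{-1/4}\}\subset\R^4,
\]
asymptotic to the inclusion of the sheet, with
$\|\sigma^*g-g_E\|_{C^2}\le\alpha$ and $|d\circ\sigma-d^0|\le C(\alpha)$.
\end{Proposition}

\begin{proof}
Consider a sequence with $\eta_i,\eps_i,\kappa_i\to0$, and points $y_i$ over the
sheet with $d^0(y_i)\ge D_1$. Assume that $d^0(y_i)\to\infty$ or that
$|y_i|\le2\eps_i^{-1/4}$. Fix $t\in(0,1]$. By Proposition~\ref{prop:end}, either
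$d(y_i,t)/\sqrt t\to\infty$, or $\varrho(y_i,t)/\sqrt t\le\eps_i^{-1/2}$ for large
$i$. By \eqref{eq:levels} and Proposition~\ref{prop:pseudo}, the flows
$(\widetilde M_i,g_i(t),y_i)$ converge to static $\R^4$ for $0<t\le1$.

After passing to a subsequence, $d^0(y_i+\cdot)$ tends to infinity or to a
function that is positive off a line. On $\{d^0\ge D_1\sqrt t\}$,
Proposition~\ref{prop:end} gives
\[
 |g(t)-g_C|\le Ct/(d^0)^2,\qquad |u(y,t)-y|\le C\sqrt t .
\]
The limit flow is static and $t$ is arbitrary. Hence the inclusions of the sheet
converge to a local isometry from the complement of a line into $\R^4$, which
extends to an isometry. We take it to be the identity. The limit of $u-y_i$ is a
Lipschitz solution of the heat equation whose initial value is the identity off
a line. So it is the identity at all times.

Consequently, if $D$ is large and the parameters are small, $u$ is $C^3$-close to
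an isometry on the unit ball about each $y$ with $d^0(y)\ge D$, and $u(y)$ is
close to $y$. This defines $\sigma$ on $\{d^0\ge D\}$. Every other point of
$\Omega_\eps$ lies within $CD$ of such a $y$ with $|y|\le2\eps^{-1/4}$. After
decreasing the parameters, we can invert $u$ on the ball of radius $10CD$ about
$y$ in $\widetilde M$. These local inverses agree on overlaps, since the
inclusion of $\{d^0\ge D\}$ is close to each of them. The last estimate follows
from Proposition~\ref{prop:end} and \eqref{eq:lip}.
\end{proof}

In a harmonic chart the vector field is determined by the metric, through
$V^a=\frac12y^a+g^{bc}\Gamma^a_{bc}$. On functions we then have
$\Delta_V=g^{ab}\partial_a\partial_b+\frac12y\cdot\partial$, and
\[
 -2E_{ab}=\Delta_V(g_{ab})+g^{-1}*g^{-1}*\partial g*\partial g .
\]
Suppose two metrics are $2\alpha$-close to $g_E$ in $C^2$ and have the same $E$.
Then their difference $h$ satisfies
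\begin{equation}\label{eq:diff}
 \Delta_V|h|^2\ge-C\alpha|h|^2 .
\end{equation}
So does any solution of the linearized equation. A direct computation gives
$(\Delta_{g_E}+\frac12y\cdot\partial)\langle y'\rangle^{-1}
\le-\frac14\langle y'\rangle^{-1}$. Hence, for small $\nu,\alpha>0$, the function
$\psi=\langle y'\rangle^{-1}\langle y\rangle^\nu$ satisfies
$\Delta_V\psi\le-\psi/8$. Fix such an $\alpha$ with $C\alpha<1/8$. The maximum
principle for $|h|^2/\psi$ gives the following Liouville property.
\begin{itemize}
\item[(L)] If \eqref{eq:diff} holds on $\R^4$ and
$|h|^2\le C\langle y'\rangle^{-1}$, then $h=0$.
\end{itemize}

The next result recovers the parity computed in \cite{BC}.

\begin{Proposition}\label{prop:round}
Let $N=\bigsqcup S^3/\Gamma_i$ carry the metric $(1-\eta)g_{S^3}$, with $\eta$
small. Among all fillings satisfying \textnormal{(T)} there is exactly one class
of expanders with $\Sc>0$. It lives on $\bigsqcup\R^4/\Gamma_i$ and is
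nondegenerate.
\end{Proposition}

\begin{proof}
Bryant's rotationally symmetric expander with positive curvature \cite{Bry,Cho}
gives existence. Consider any solution. As there are no necks, all levels of
$\varrho$ are regular, and all points are almost flat. Hence $\cL_Vg\ge\frac12g$,
and the flow of $-V$ contracts $\widetilde M$ to a point. So $\widetilde M$ has one
end, and the deck group fixes a point. By (T), $\widetilde M$ is a filling of
$S^3$ and the deck group is $\Gamma_i$. On $\widetilde M$,
Proposition~\ref{prop:chart} gives an equivariant harmonic chart defined on all
of $\R^4$, which is onto by completeness. Uniqueness follows from (L). So does
nondegeneracy, once we subtract a Lie derivative to arrange $\dot u=0$.
\end{proof}

Fix a small $\eta$ from now on, and let $\bar g$ be this expander on $\R^4$ in its
harmonic chart. Note that $|\Ric_{\bar g}|\ge c\langle y\rangle^{-2}$. Write
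$\cE(k)$ for the tensor $E$ of $\bar g+k$ in harmonic coordinates. The
linearization $\mathscr L:\cD^j\to\cC^j$ of $\cE$ at zero is Fredholm of index
zero, since it differs from the linearization on the slice by lower-order terms
with decaying coefficients. It is injective by (L). So $\cE$ has a smooth inverse
near zero.

Any pair has the same Taylor polynomials as the model over the round part of the
sheet. Hence $k=\sigma^*g-\bar g$ lies in $C^\infty_{-5}$ on $\Omega_\eps$.

\begin{Lemma}\label{lem:limit}
Let $\delta$ and $\kappa$ be small, and let $w$ range over a bounded set of
Schwartz tensors supported in $\{|\zeta|\le0.2\}$, with
$\|w\|_{\cC^4}\le C\delta$. Consider $\kappa$-admissible pairs with $\cE(k)=w$ on
$\Omega_\eps$. As $\eps\to0$, the difference $k-\cE^{-1}(w)$ tends to zero
uniformly in every Schwartz seminorm on $\{|\zeta|\le0.6\}$. If there is no neck
at $\mp e_1$, the same holds on $\{\pm\zeta\le0.6\}$.
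\end{Lemma}

\begin{proof}
The difference $h$ is bounded, satisfies \eqref{eq:diff}, and is $O(r^{-5})$. By
\eqref{eq:power} we may compare $|h|^2$ with $C_pd^{-2p}+\eps'd^{-1}$ where $d$ is
large, and let $\eps'\to0$. This gives $|h|\le C_p(1+d^0)^{-p}$ for all $p$,
uniformly in $\eps$. As $\eps\to0$, the sets $\Omega_\eps$ exhaust $\R^4$, and
$\liminf d^0\ge c|y'|$. Every local limit of $h$ therefore vanishes by (L). On
neighborhoods of the stated sets $d^0\ge c|y|-C$. Interior estimates and
interpolation complete the proof.
\end{proof}

\subsection{Cutting a handle}

Let $N'$ contain a sheet with necks at both $\pm e_1$. Let $N$ be obtained by
cutting along its equator and adding two hemispheres. Thus $N$ has two sheets
$F_\pm$, and $F_\pm$ has one neck, at $\pm e_1$. We assume that each component of
$N$ contains a summand other than $F_\pm$. Attaching a one-handle along the two
hemispheres turns a filling of $N$ into a filling of $N'$.

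\begin{Proposition}[Excision]\label{prop:excision}
Let $\mathfrak X'$ be a class of fillings of $N'$ satisfying \textnormal{(T)}. Let
$\mathfrak X$ consist of the fillings of $N$ that belong to $\mathfrak X'$ once
the handle is attached. Then $p(\mathfrak X)=p(\mathfrak X')$.
\end{Proposition}

\begin{proof}
By van Kampen's theorem, the fillings in $\mathfrak X$ satisfy (T). Use the
metrics of Lemma~\ref{lem:necks} on $N$ and $N'$, with the same necks. Choose the
maps $\iota$ to agree on the common part, and to be the inclusion on all three
sheets minus their necks. We also require $\iota$ to embed a fixed small ball of
every other summand into $S^3$. The two problems will be coupled in the manner of
Schwarz's alternating method.

\emph{Step 1.} Consider the open set of pairs on fillings in $\mathfrak X$ such
that $\Sc>0$, and $u$ has inverse branches $\sigma_\pm$ on
$\Omega_\pm=\{\pm\zeta\le0.5\}$, asymptotic to $F_\pm$, with
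\[
 \|k_\pm\|_{\cC^4(\Omega_\pm)}<\delta,\qquad k_\pm=\sigma_\pm^*g-\bar g .
\]
The two branches differ at infinity, so their images are disjoint. The tensors
$k_\pm\in\cC^4$ are $C^1$ functions on each slice, because slices are modeled on
$\cD^{10}$. Choose cutoff functions of $\zeta$ with
\[
 \chi_\pm=\begin{cases}1,&\pm\zeta\le0.3,\\0,&\pm\zeta\ge0.4,\end{cases}
 \qquad
 \xi_\pm=\begin{cases}0,&\pm\zeta\le-0.2,\\1,&\pm\zeta\ge-0.1.\end{cases}
\]
Define
\begin{gather*}
 S_\pm=\cE(\chi_\pm k_\pm)-\chi_\pm\cE(k_\pm),\qquad k^*=\cE^{-1}(S_++S_-),\\
 T_\pm=\cE(\xi_\pm k^*)-\xi_\pm\cE(k^*).
\end{gather*}
The tensors $S_\pm$ and $T_\pm$ are supported where the respective cutoffs vary.
The drift derivative cancels in $S_\pm$, so $\|S_\pm\|_{\cC^2}\le C\delta$. We
have $\cE(k^*)=0$ on $\{|\zeta|<0.3\}$, so $k^*$ satisfies \eqref{eq:diff} there.
The barriers $\sum_\pm(0.28|y|\pm y^1)^{-p}$ and interior estimates show that
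$k^*$ is Schwartz on $\{|\zeta|\le0.2\}$. Every Schwartz seminorm obeys
\begin{equation}\label{eq:T}
 \|T_\pm\|\le C\sup_{|\zeta|\le0.3}|k^*| .
\end{equation}
The same estimates apply to the differentiated equation. Thus
\begin{equation}\label{eq:coupled}
 E=\lambda\,\bigl((\sigma_+)_*T_++(\sigma_-)_*T_-\bigr),\qquad0\le\lambda\le1,
\end{equation}
is a family of equations of the form \eqref{eq:general}.

\emph{Step 2.} We show that the solutions of \eqref{eq:coupled} form a compact set
if first $\delta$ and then $\eps$ are small. On the support of $E$ we have
$|\Ric|\ge c\langle y\rangle^{-2}$. By \eqref{eq:T} and interior estimates, each
solution is $C\delta$-admissible and satisfies the hypothesis of
Proposition~\ref{prop:compact}. The branches $\sigma_\pm$ agree with those of
Proposition~\ref{prop:chart}. Put $l_\pm=\cE^{-1}(\lambda T_\pm)$. By
Lemma~\ref{lem:limit}, $k_\pm=l_\pm+o(1)$ as $\eps\to0$. Since $\chi_\pm=1$ on the
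support of $T_\pm$, we have $(\chi_\pm-1)\mathscr Ll_\pm=O(\delta^2)$. Therefore,
in $\cC^2$,
\[
 S_\pm=\mathscr L\bigl((\chi_\pm-1)l_\pm\bigr)+O(\delta^2)+o(1),\qquad
 k^*=\sum_\pm(\chi_\pm-1)l_\pm+O(\delta^2)+o(1).
\]
The sum vanishes on $\{|\zeta|\le0.3\}$. By \eqref{eq:T}, $T_\pm$ is
$O(\delta^2)+o(1)$, and hence so are $l_\pm$ and $k_\pm$. In particular
$\|k_\pm\|_{\cC^4}\le\delta/2$. The branches extend with uniform bounds beyond
$\Omega_\pm$. So the limits given by Proposition~\ref{prop:compact} remain in our
open set.

By Proposition~\ref{prop:chart} and Lemma~\ref{lem:limit} with $w=0$, this open
set contains every expander with $\Sc>0$ on a filling in $\mathfrak X$. The parity
at $\lambda=0$ is therefore $p(\mathfrak X)$. By Lemma~\ref{lem:parity}(ii), so is
the parity at $\lambda=1$.

\emph{Step 3.} Let $\lambda=1$, so that $\cE(k_\pm)=T_\pm$. By the choice of
supports,
\[
 \cE(\chi_\pm k_\pm)=T_\pm+S_\pm=\cE(\xi_\pm k^*)\qquad\text{on }\R^4 .
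\]
Now (L) gives
\begin{equation}\label{eq:match}
 \chi_\pm k_\pm=\xi_\pm k^* .
\end{equation}
In particular $k_+=k_-$ near $\zeta=0$. Delete the half-spaces
$\sigma_\pm(\{\pm\zeta<0\})$, which contain the support of $E$, and identify their
boundaries. Topologically this attaches the handle. We obtain an expander with
$\Sc>0$ on a filling in $\mathfrak X'$. The glued map $u$ is harmonic with the
prescribed data, so it is the map $u$ of this expander.

Conversely, take such an expander. By Lemma~\ref{lem:limit}, its tensor $k'$ is
$o(1)$ on $\{|\zeta|\le0.6\}$. Cut along $\sigma(\{\zeta=0\})$, add two
half-spaces, and set $k_\pm=\xi_\pm k'$. The map $u$ extends as the identity on
the half-spaces. We have $S_++S_-=\cE(\chi_+\chi_-k')$, so $k^*=\chi_+\chi_-k'$
and $\cE(k_\pm)=T_\pm$. By \eqref{eq:match}, the two constructions are mutually
inverse, and they are continuous.

\emph{Step 4.} By the choice of $\iota$, the map $u$ defines a harmonic chart on a
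distant ball in every end, away from the sheets being cut. These charts are
common to both problems. Choose a small perturbation in them which makes the
solutions for $\mathfrak X'$ nondegenerate, and add it to \eqref{eq:coupled} as
well. Step~3 still gives a bijection between the perturbed solutions near the
unperturbed ones. It remains to show that the solutions of the coupled equation
are nondegenerate.

Take a solution of its linearization. After subtracting a Lie derivative, we may
assume that $\dot u=0$ on $\sigma_\pm(\Omega_\pm)$. Since $\mathscr L$ is
injective, the computation in Step~3 gives $\chi_\pm\dot k_\pm=\xi_\pm\dot k^*$.
The variation therefore glues to a solution of the linearized equation for
$\mathfrak X'$, which equals $\cL_Y(g,V)$ for some $Y$. Then $\dot u=du(Y)$, so
$Y=0$ on $\sigma(\{|\zeta|\le0.5\})$. Hence $\dot k^*=0$ on $\{|\zeta|\le0.3\}$,
and $\dot k_\pm=0$. The original variation is thus the Lie derivative along $Y$,
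extended by zero to the half-spaces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
Let $\mathfrak X_0$ be the class of fillings diffeomorphic to the interior of
$X_N$. Build $X_N$ from orbifolds $D^4/\Gamma_i$, with $\Gamma_i$ possibly trivial,
by attaching one-handles. Insert a sheet in the middle of each handle, and cut
these sheets one at a time. By Proposition~\ref{prop:excision},
$p(\mathfrak X_0)$ equals the parity of a class of fillings of
$\bigsqcup S^3/\Gamma_i$ which satisfy (T) and include $\bigsqcup\R^4/\Gamma_i$.
This parity is odd by Proposition~\ref{prop:round}.
\end{proof}

\section{Ricci flows out of almost conical metrics}\label{sec:flows}

Fix a connected positive link $(N,\gamma)$. Let $\cK$ be the set of expanders in
Theorem~\ref{thm:parity}, taken in polar gauge. For a tensor on $\sC$, put
\[
 [h]_k=\sum_{j\le k}\sup_{\sC}r^j|\nabla^jh| .
\]
We consider metrics $\mathfrak g$ on $\sC$ for which $[\mathfrak g-g_C]_k$ is
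finite for every $k$ and small for $k=3$.

\subsection{Trapped flows}

A \emph{flow out of $\mathfrak g$} is a complete Ricci flow $(g(t))_{t>0}$ on an
orbifold $M\supset\sC$ with the following two properties. Each set
$M\setminus\{r>r_1\}$ is compact, and $g(t)\to\mathfrak g$ locally smoothly on
$\sC$ as $t\to0$. Put
\[
 \dev(t)=\inf\|t^{-1}\phi^*g(t)-g_q\|_{C^2(g_q)} .
\]
The infimum is over $q\in\cK$ and over diffeomorphisms $\phi:M_q\to M$ that equal
the dilation by $\sqrt t$ on $\{r\ge1\}$. We call $t^{-1}\phi^*g(t)$ a
\emph{rescaled slice}. The flow is \emph{$\rho$-trapped} if $\dev(t)\le\rho$ for
all $t$, where $\rho$ is small.

\begin{Lemma}\label{lem:trapped}
Let $\mathfrak g_i\to\mathfrak g$ locally smoothly, with $[\mathfrak g_i-g_C]_k$
bounded for each $k$. Then $\rho$-trapped flows out of $\mathfrak g_i$ satisfy
$|\nabla^j\Rm|\le C_jt^{-1-j/2}$, and they subconverge to a $\rho$-trapped flow
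out of $\mathfrak g$. On $\{r\ge1\}$, their rescaled slices differ from the
rescaled second-order Taylor polynomials by a bounded set in $C^\infty_{-6}$.
\end{Lemma}

\begin{proof}
Since $\cK$ is compact, the rescaled slices have bounded curvature. Their cores
have bounded diameter and are noncollapsed. Shi's estimates give the derivative
bounds. Pseudolocality \cite{Per1,CTY} on the universal cover, together with
\cite[Theorem~14.16]{Chow}, gives uniform smooth bounds down to $t=0$ on each
rescaled annulus. This proves the last assertion. Hamilton's compactness theorem
gives the limit, and the condition $\dev\le\rho$ passes to it.
\end{proof}

\subsection{Isolation of the set of expanders}

\begin{Proposition}\label{prop:isolation}
For small $\rho$, every $\rho$-trapped flow out of $g_C$ is the self-similar flow
of an element of $\cK$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:trapped}, the rescaled slices of these flows form a compact
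set, which shrinks to $\cK$ as $\rho\to0$. In particular, they have $\Sc>0$ for
small $\rho$. Write such a flow as a solution $g(s)$ of \eqref{eq:rescaled} with
$V=\mathbf X$ on the end. Fix $(\bar M,\bar g,\nabla\bar F)\in\cK$, where
$\bar F=Q$ by Lemma~\ref{lem:gradient}.

\emph{Step 1.} We show that $g(s)-\bar g$ has Gaussian decay, uniformly in $s$ and
in the flow. This difference is bounded in $C^\infty_{-6}$. Cut it off to a
distant end, where it is small in $\cC^{12}$, and add it to $\bar g$. Move the
resulting family into the time-dependent slice through $(\bar g,\nabla\bar F)$.
Outside a compact set, the new difference solves the DeTurck form of
\eqref{eq:rescaled}. It has Gaussian decay by Lemma~\ref{lem:linear}(iii), and so
does the DeTurck vector field $W$. The change of gauge conjugates
$\partial_s-\mathbf X$ to $\partial_s-\mathbf X-W$ and is asymptotic to the
identity. Integrating from infinity shows that its displacement has Gaussian
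decay. This proves the claim.

\emph{Step 2.} For a metric $g$ and a function $F$, put
\[
 \Phi=\Ric+\tfrac12g-\nabla^2F,\qquad
 \mathcal E_g(F)=2\Delta F+|\nabla F|^2-\Sc-F-4 .
\]
Both vanish on an expander with $F=Q$. The Bianchi identity gives
\begin{equation}\label{eq:bianchi}
 \dv(e^F\Phi)=-\tfrac12e^F\,d\,\mathcal E_g(F).
\end{equation}
Let $g$ be a rescaled slice, and let $F_0=\bar F$ on the end. Then
$\mathcal E_g(F_0)$ has Gaussian decay. With $F=F_0+2\log v$, the equation
$\mathcal E_g(F)=0$ becomes
\[
 4\Delta_{\nabla F_0}v=2v\log v-\mathcal E_g(F_0)\,v .
\]
For $\beta<1$, a large $A$, and then a large $B$, the functions
\[
 \max\{A^{-1},1-Be^{-\beta r^2/4}\},\qquad\min\{A,1+Be^{-\beta r^2/4}\}
\]
are a subsolution and a supersolution. So there is a solution $F_g$ with
$F_g-\bar F\to0$, and it is unique by the maximum principle. By interior
estimates, $F_g-\bar F$ has Gaussian decay, uniformly in $g$. By uniqueness, $F_g$
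depends continuously on $g$.

\emph{Step 3.} The variation of the density
$\ell(g,F)=(\Sc+|\nabla F|^2+F+3)e^FdV$ is
\[
 \delta\ell=-\bigl[\langle\dot g,\Phi\rangle
 +\mathcal E_g(F)(\dot F+\tfrac12\tr\dot g)\bigr]e^FdV
 +d\,\mathcal B_{g,F}(\dot g,\dot F),
\]
where the three-form $\mathcal B_{g,F}$ is linear in $(\dot g,\dot F)$ and their
first derivatives. Suppose $g-\bar g$ and $F-\bar F$ have Gaussian decay. Define
\[
 \cS(g,F)=\lim_{a\to\infty}\Bigl[\int_{M\setminus\{r>a\}}\!\ell(g,F)
 -\int_{\bar M\setminus\{r>a\}}\!\ell(\bar g,\bar F)
 -\int_{r=a}\mathcal B_{\bar g,\bar F}(g-\bar g,F-\bar F)\Bigr].
\]
The boundary term cancels the linear part of the integrand, and the quadratic
remainder has Gaussian decay. So the limit exists, and it is continuous on
families with uniform Gaussian decay. For variations with Gaussian decay, the
boundary terms cancel in the limit, and
\begin{equation}\label{eq:variation}
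 \delta\cS=-\int\bigl[\langle\dot g,\Phi\rangle
 +\mathcal E_g(F)(\dot F+\tfrac12\tr\dot g)\bigr]e^FdV .
\end{equation}
By definition, $\cS$ is invariant under compactly supported diffeomorphisms. By
\eqref{eq:bianchi} and \eqref{eq:variation}, it is also invariant under those
whose displacement has Gaussian decay. We may replace $F-\bar F$ by
$e^{F-\bar F}-1$ in the boundary term, so $\cS$ is convex in $e^F$. Therefore
$F_g$ minimizes $\cS(g,\cdot)$.

Put $m(s)=\cS(g(s),F_{g(s)})$. Minimality and continuity of $F_g$ allow us to
differentiate $m$ with $F$ held fixed. We have
$\partial_sg=-2\Phi+\cL_{V-\nabla F}g$, and $V-\nabla F$ has Gaussian decay. By
\eqref{eq:bianchi} and \eqref{eq:variation},
\begin{equation}\label{eq:monotone}
 m'(s)=2\int|\Phi|^2e^FdV .
\end{equation}

\emph{Step 4.} The functional $\cS(g,Q)$ takes finitely many values on $\cK$.
Indeed, at $q\in\cK$ choose finitely many compactly supported tensors spanning the
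cokernel. The elements $h$ of the slice for which $E$ lies in their span form a
finite-dimensional real-analytic manifold. By Lemma~\ref{lem:linear}(iii), these
$h$ and the tangent vectors of this manifold have locally uniform Gaussian decay.
Near $q$, the set $\cK$ is the analytic subset $\{E=0\}$, so it is locally
connected by piecewise analytic arcs. Along these arcs $\cS$ is constant, by
Lemma~\ref{lem:gradient} and \eqref{eq:variation}. The claim follows since $\cK$ is
compact.

For small $\rho$, the function $m$ therefore stays in a short interval that
contains only one value of $\cS|_{\cK}$. By \eqref{eq:monotone}, along suitable
sequences $s\to\pm\infty$ the slices converge to expanders with $\Sc>0$. So both
limits of $m$ equal that value, and $\Phi\equiv0$. Then
$\partial_sg=\cL_{V-\nabla F}g$, and by uniqueness $F_g$ is transported by the same
diffeomorphisms. Hence the flow is the self-similar flow of the expander
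$(g(0),\nabla F_{g(0)})$. The polar chart of this expander differs from the given
chart by an isometry of the end of the cone which is asymptotic to the identity.
The two charts therefore agree.
\end{proof}

\subsection{Existence of trapped flows}

Fix $\rho$ as in Proposition~\ref{prop:isolation}.

\begin{Theorem}\label{thm:model}
There are $k$ and $\eps>0$ such that every $\mathfrak g$ with
$[\mathfrak g-g_C]_k\le\eps$ admits a $\rho$-trapped flow. If an involution of $N$
preserves $\gamma$ and $\mathfrak g$, the flow can be chosen so that the
involution extends to an isometric involution of it.
\end{Theorem}

\begin{proof}
\emph{Step 1.} We can choose $k$ and $\eps_1$ so that every $\rho$-trapped flow out
of a metric with $[\mathfrak g-g_C]_k\le\eps_1$ is $\rho/2$-trapped. Otherwise take
counterexamples with $k\to\infty$ and $\eps_1\to0$, rescaled so that
$\dev(1)\ge\rho/2$. By Lemma~\ref{lem:trapped} they subconverge to a
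$\rho$-trapped flow out of $g_C$. The estimate on the end makes the convergence at
time $1$ uniform in $C^2$. This contradicts Proposition~\ref{prop:isolation}.

\emph{Step 2.} Suppose that $[\mathfrak g-g_C]_k\le\eps_1$, and that the dilation
by $e^{P/2}$ pulls $\mathfrak g$ back to $e^P\mathfrak g$ for some $P>0$. Put
$\mathfrak g_\lambda=g_C+\lambda(\mathfrak g-g_C)$. Let $\cK_\lambda$ be the set of
$\rho$-trapped flows out of $\mathfrak g_\lambda$ for which this dilation extends
to a diffeomorphism $\psi$ with $\psi^*g(e^Pt)=e^Pg(t)$. By
Lemma~\ref{lem:trapped}, these are gauge classes of $P$-periodic solutions of
\eqref{eq:rescaled} in the sense of Section~\ref{sec:slices}. The role of
$g_\gamma$ is played by the rescaled Taylor polynomial of $\mathfrak g_\lambda$.
The set $\bigcup_\lambda\cK_\lambda$ is compact by Lemma~\ref{lem:trapped}, and it
is open among all periodic solutions by Step~1. Hence $p(\cK_1)=p(\cK_0)$.

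By Proposition~\ref{prop:isolation}, $\cK_0=\cK$ as a set. We claim that the
periodic and stationary parities agree. At $q\in\cK$, the periodic linearization
is $L-\partial_s$, where $L=\Delta_{\nabla Q}+2\Rm$ is symmetric in $L^2(e^QdV)$. A
periodic solution of $\partial_sh=Lh$ has Gaussian decay and satisfies
\[
 \frac d{ds}\langle Lh,h\rangle=2\|Lh\|^2 ,
\]
so it is independent of $s$. Both the periodic and the stationary operator have
index zero. It follows that $L-\partial_s$ is an isomorphism on tensors whose
average in $s$ vanishes. Thus a space $\mathcal P$ of time-independent
perturbations that spans the stationary cokernels also spans the periodic ones.
In each slice, the manifold $\mathcal Z$ of perturbed stationary solutions is then
a submanifold of full dimension in the periodic one. They coincide near $\cK$,
which proves the claim. By Theorem~\ref{thm:parity}, $p(\cK_1)=1$.

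So $\cK_1$ is nonempty. By Lemma~\ref{lem:parity}(iv), an involution as in the
statement fixes an element of $\cK_1$, and so extends to an isometry of that flow.
The square of this isometry is the identity on the end, hence everywhere.

\emph{Step 3.} For general $\mathfrak g$, cut off $\mathfrak g-g_C$ outside
$\{e^{-i}\le r\le e^i\}$ and extend periodically in $\log r$. If $\eps$ is a small
multiple of $\eps_1$, Step~2 applies to the resulting metrics. Let $i\to\infty$ and
use Lemma~\ref{lem:trapped}. The involutions pass to the limit.
\end{proof}

\section{Ricci flow through AC singularities}\label{sec:through}

\subsection{Flows out of isolated conical singularities}

\begin{proof}[Proof of Theorem~\ref{thm:conical}]
On the $i$th end, cut off $g_0-g_C$ outside $\{r\le r_1\}$ to obtain a metric
$\mathfrak g_i$ on the whole cone. For small $r_1$, Theorem~\ref{thm:model} gives a
flow $(M_i,g_i(t))$ out of $\mathfrak g_i$. If $N_i$ is not orientable, apply the
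theorem on its orientation cover and divide by the involution. In this case the
orbifold singularities need not be isolated. Let $\cM_+$ be obtained by attaching
$M_i\setminus\{r\ge r_1\}$ to $\cM_0$ along $\{0<r<r_1\}$.

By Borel's lemma there is a smooth family of metrics on a large compact part of
$\cM_0$ whose Taylor series at $t=0$ is that of the formal Ricci flow from $g_0$.
Join it to the flows $g_i(t)$ by a cutoff on $\{r_1/2<r<r_1\}$, where the Taylor
series agree. The resulting metrics $\tilde g(t)$ on $\cM_+$ satisfy
\[
 |\tilde\nabla^j\widetilde\Rm|\le C_jt^{-1-j/2},\qquad
 |\tilde\nabla^j(\partial_t\tilde g+2\widetilde\Ric)|\le C_{j,p}t^p
 \qquad\text{for all }j,p .
\]
Solve the Ricci--DeTurck flow $\tilde g+h$ with background $\tilde g(t)$, starting
from $h=0$ at a time $t_0>0$. As long as $|h|$ is below a universal constant, the
maximum principle gives
\[
 \frac d{dt}\max|h|\le\frac Ct\max|h|+C_pt^p .
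\]
For $p>C$ this yields $|h|\le C_pt^{p+1}$, uniformly in $t_0$. Interior estimates
at the scale $\sqrt t$ give the same decay for all derivatives. So the solutions
exist up to a uniform time $T$, and they subconverge as $t_0\to0$. The limiting
DeTurck vector field vanishes to infinite order at $t=0$. Integrating it from
$t=0$ gives a Ricci flow $g(t)$ such that $g(t)-\tilde g(t)$ also vanishes to
infinite order.

This proves smooth convergence on $\cM_0$ and the curvature bound. Since $g_i(t)$
is trapped, the diameter of $M_i\setminus\{r>a\}$ is at most $C(a+\sqrt t)$. This
gives Gromov--Hausdorff convergence. The blow-ups of $\mathfrak g_i$ at the tip
converge to $g_C$. So the assertion on blow-ups follows from
Lemma~\ref{lem:trapped}, Proposition~\ref{prop:isolation} and
Lemma~\ref{lem:gradient}.
\end{proof}

\subsection{The singular time slice}

We use the following result of Li--Yan--Zhang
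\cite[Theorem~1.2 and Corollary~1.3]{LYZ}. Let $z$ be a singular point at which
one tangent flow is generated by a smooth AC shrinker $(\hat M,\hat g,\hat f)$.
Let $f(t)$ be the potential of the conjugate heat kernel measure $\nu_{z;t}$. Then
$z$ is isolated in the singular set. Moreover, there are embeddings
$\Theta_s:\hat M\to\cM$ such that
\begin{equation}\label{eq:LYZ}
 \begin{gathered}
 G(s)=e^s\Theta_s^*g(-e^{-s})\to\hat g,\qquad
 F(s)=\Theta_s^*f(-e^{-s})\to\hat f,\\
 \partial_s\Theta_s=-d\Theta_s(\nabla^GF),
 \end{gathered}
\end{equation}
with locally smooth convergence as $s\to\infty$. On the ends of $\hat M$ we use
coordinates in which $\hat\nabla\hat f=\mathbf X$. In these coordinates the
self-similar flow $\hat g(t)$ converges smoothly to the asymptotic cone $g_C$ as
$t\nearrow0$.

\begin{Lemma}\label{lem:slice}
Under the hypotheses of Theorem~\ref{thm:main}, the manifold $(\cM_0,g(0))$
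satisfies the hypotheses of Theorem~\ref{thm:conical}. Its ends correspond to the
ends of the shrinkers.
\end{Lemma}

\begin{proof}
The time-zero slice of the completion is compact, so there are finitely many
singular points. Fix one of them, $z$. A nonflat noncompact shrinker satisfies
$\Sc\ge cr^{-2}$ near infinity \cite{CLY}, so its cone has positive scalar
curvature.

Fix a large $A$, and put $B_s=\Theta_s(\hat M\setminus\{r>A\})$. By
\eqref{eq:LYZ}, the boundary of $B_s$ moves strictly inward for large $s$. Hence
\[
 \Psi(Ae^{-s/2},\theta)=\Theta_s(A,\theta),\qquad s\ge s_0,
\]
is a diffeomorphism onto $B_{s_0}\setminus\bigcap_sB_s$; compare
\cite[Section~6]{LYZ}. Since $\nabla^GF\to\mathbf X$, the maps
$(r,\theta)\mapsto\Theta_s^{-1}\Psi(re^{-s/2},\theta)$ converge smoothly to the
identity on $\{A\le r\le2A\}$. The flows $e^s\Theta_s^*g(e^{-s}t)$ converge to
$\hat g(t)$ for $-1\le t<0$. For large $A$, pseudolocality and Shi's estimates
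bound them uniformly in every $C^k$ norm near this annulus, up to $t=0$. Their
time-zero metrics therefore exist and converge to $g_C$. This proves that
$r^j|\nabla^j(\Psi^*g(0)-g_C)|\to0$ for all $j$.

The scalar curvature blows up at each point of $\bigcap_sB_s$. The sets
$B_s\times\{-e^{-s}\}$ converge to $z$ in the completion, so the sets $B_s$ of
distinct singular points are disjoint for large $s$. It remains to show that the
curvature stays bounded outside the sets $B_{s_0}$. Suppose
$|\Rm|(x_i,t_i)\to\infty$. A subsequence converges to a singular point $z$, and
then $\nu_{x_i,t_i;t}\to\nu_{z;t}$ for each $t<0$. Let $\chi$ be a cutoff function
supported in $B_{s_0}$ and equal to one on $B_{s_0+1}$. Its Laplacian is bounded
up to time zero. Hence
\[
 \liminf_i\chi(x_i)\ge\int\chi\,d\nu_{z;t}-C|t| .
\]
By \eqref{eq:LYZ}, the right side tends to one as $t\to0$. So $x_i\in B_{s_0}$ for
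large $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:conical} to $(\cM_0,g(0))$. On $\cM_0$, both flows are
smooth up to $t=0$ and have the same Taylor series there. This proves (i), (ii)
and (iv).

We claim that $\Sc\ge c/(r^2+t)$ near the tips for small $t>0$. For
$r\ge A\sqrt t$ with $A$ large, this follows from
$|\Sc_{g(t)}-\Sc_{g(0)}|\le Ctr^{-4}$. For $r\le A\sqrt t$, it follows from (ii)
and the compactness of $\cK$. Hence, for all $t'<0$,
\[
 \liminf_{t\searrow0}\min\Sc_{g(t)}\ge\inf_{\cM_0}\Sc_{g(0)}\ge\min\Sc_{g(t')} .
\]

Let $\boldsymbol\mu_0(\tau)$ be the infimum of $\cW(\cdot,\tau)$ over compactly
supported densities on $(\cM_0,g(0))$. For $t<0$, Perelman's monotonicity and
smooth convergence give $\boldsymbol\mu(g(t),\tau-t)\le\boldsymbol\mu_0(\tau)$. For
$0<t_1<\tau$, evolve any density on $(\cM_+,g(t_1))$ backward by the conjugate heat
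equation. Then $\cF$ stays bounded above, and hence so does the integral of
$H/(r^2+t)$ near the tips. There the metrics $g(t)$ are uniformly bi-Lipschitz to
rescaled expanders, so they satisfy a uniform Sobolev inequality. The cutoff
argument in Step~1 of Proposition~\ref{prop:pseudo} now gives
$\liminf_{t\searrow0}\cW(H(t),\tau-t)\ge\boldsymbol\mu_0(\tau)$. By monotonicity,
$\boldsymbol\mu(g(t_1),\tau-t_1)\ge\boldsymbol\mu_0(\tau)$. This proves (iii).
\end{proof}

\end{document}
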